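# Reflections on walls and reducedness of moduli schemes over preprojective algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sekiya and Yamaura proved that reflection functors induce isomorphisms of moduli varieties of modules over a preprojective algebra when the stability parameter is sufficiently general. In characteristic zero we treat arbitrary parameters and work with the natural scheme structures. We replace genericity by a weaker numerical condition, which is sharp. We then prove that every moduli scheme of semistable modules over a deformed preprojective algebra is reduced and normal, removing the flatness hypothesis from a theorem of Zhou. The same method shows that the Hilbert scheme of $n$ points on a surface with ADE singularities is reduced for all $n$. This answers a question of Jelisiejew, previously settled for $n\le 7$.

## 1. Introduction

### Setting

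Let $K$ be an algebraically closed field of characteristic zero. Let $Q$ be a finite quiver with vertex set $I$, with loops allowed, and let $\overline Q$ be its double. Put $\operatorname{sgn}(c)=1$ and $\operatorname{sgn}(c^*)=-1$ for arrows $c$ of $Q$, and set
$$\rho_i=\sum_{c\in\overline Q,\ h(c)=i}\operatorname{sgn}(c)\,cc^*,\qquad \Pi=K\overline Q/(\rho_i:i\in I).$$

For $\alpha\in\mathbb N^I$, let $R(\alpha)$ be the space of representations $x$ of $\overline Q$ on the spaces $V_i=K^{\alpha_i}$, and let $G=\prod_i GL(V_i)$. Write $x_\gamma$ for the matrix of a path, or linear combination of paths, $\gamma$. The moment map has components $\mu_i(x)=x_{\rho_i}$.

A *parameter* is a pair $\zeta=(\lambda,\theta)\in K^I\times\mathbb Q^I$. Put $\zeta_i=(\lambda_i,\theta_i)$ and $\zeta(\beta)=(\lambda\cdot\beta,\theta\cdot\beta)$. Let $Z_\lambda(\alpha)\subset R(\alpha)$ be the closed subscheme defined by $\mu_i=\lambda_i$ for all $i$. A module of dimension vector $\alpha$ is $\theta$-semistable if $\theta\cdot\alpha=0$ and $\theta$ is nonnegative on all submodules. King's construction [Ki] gives the moduli scheme
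$$\mathcal M_\zeta(\alpha)=Z_\lambda(\alpha)^{\theta\text{-ss}}/\!/G .$$
We do not pass to its reduced structure. We take it to be empty if $\alpha\in\mathbb Z^I\setminus\mathbb N^I$. Write $Z(\alpha)=Z_0(\alpha)$ and $N(\alpha)=\mathcal M_0(\alpha)=\operatorname{Spec}K[Z(\alpha)]^G$.

Let $\epsilon_i$ be the coordinate vectors, and put
$$(\alpha,\beta)=2\sum_i\alpha_i\beta_i-\sum_{c\in\overline Q}\alpha_{t(c)}\beta_{h(c)},\qquad p(\alpha)=1-\tfrac12(\alpha,\alpha).$$
The Weyl group $W$ is generated by the reflections $s_i\alpha=\alpha-(\alpha,\epsilon_i)\epsilon_i$ at loop-free vertices $i$. The real roots are the $W$-translates of these $\epsilon_i$. The group acts on parameters by $(w\zeta)(w\alpha)=\zeta(\alpha)$. Finally, $S_i$ is the representation of dimension vector $\epsilon_i$ with all arrows zero.

### Previously known results

**Reflections.** Sekiya and Yamaura [SY] prove that $\mathcal M_\zeta(\alpha)$ and $\mathcal M_{w\zeta}(w\alpha)$ are isomorphic as varieties when $\lambda=0$ and $\theta$ is sufficiently general. Related results are in [CBH, Ma, Na]. A simple reflection $s_i$ gives an isomorphism of schemes whenever $\zeta_i\ne0$; see [Zh, §2].

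On the wall $\zeta_i=0$ there is instead the morphism $M\mapsto M\oplus S_i$ from $\mathcal M_\zeta(\alpha-\epsilon_i)$ to $\mathcal M_\zeta(\alpha)$. Maffei and Crawley-Boevey observed that it identifies the reduced varieties if $(\alpha,\epsilon_i)>0$; see [CB2, Lemma 2.3] for $\theta=0$. For schemes, Bertsch and Gammelgaard [BG] show that such morphisms are closed immersions. Zhou [Zh] obtains reflection isomorphisms for $(\alpha,\epsilon_i)=\pm1$ when the moment map is flat.

**Reducedness.** Extending [CB1, GG, BS], Zhou [Zh, Theorem A] proves that $\mathcal M_\zeta(\alpha)$ is reduced if the moment map is flat along the semistable locus. This hypothesis amounts to $\dim\mathcal M_\zeta(\alpha)=2p(\alpha)$. He records the general case as open. It is also known that $N(\alpha)$ is reduced for Dynkin quivers [BG], and for imaginary roots of extended Dynkin quivers [CY, §3].

**Hilbert schemes.** Jelisiejew [Je, Problem XIII] asked whether $\operatorname{Hilb}^n(S)$ is reduced when $S$ is a surface with ADE singularities. Building on [CGGS], Craw and Yamagishi [CY] prove this for $n\le7$. For all $n$ they prove that $\operatorname{Hilb}^n(S)_{\rm red}$ is normal with canonical singularities.

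### New results

**Theorem A.** Let $\zeta$ be any parameter and $\alpha\in\mathbb Z^I$.

1. If $i$ is loop-free, $\zeta_i=0$ and $(\alpha,\epsilon_i)>0$, then $M\mapsto M\oplus S_i$ is an isomorphism of schemes $\mathcal M_\zeta(\alpha-\epsilon_i)\to\mathcal M_\zeta(\alpha)$.
2. Let $w\in W$. Suppose that $|(\alpha,\beta)|\le1$ for every positive real root $\beta$ with $w\beta<0$ and $\zeta(\beta)=0$. Then $\mathcal M_\zeta(\alpha)\cong\mathcal M_{w\zeta}(w\alpha)$ as schemes.
3. Suppose that $\mathcal M_\zeta(\alpha)$ is nonempty of dimension $2p(\alpha)$. Then $\mathcal M_\zeta(\alpha)\cong\mathcal M_{w\zeta}(w\alpha)$ for all $w\in W$ if and only if $|(\alpha,\beta)|\le1$ for all real roots $\beta$ with $\zeta(\beta)=0$.

The isomorphism of [SY] is the case of (2) in which $\lambda=0$ and there is no such root $\beta$. What is new in (1) and (2) is that they hold for schemes with no flatness assumption. This is the step that leads to the next two theorems.

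**Theorem B.** For every quiver $Q$, every $\alpha$ and every $\zeta$, the scheme $\mathcal M_\zeta(\alpha)$ is reduced and normal.

Consequently, every known isomorphism between these varieties is an isomorphism of schemes. This includes Crawley-Boevey's product decomposition [CB2, Theorem 1.1].

**Theorem C.** Let $n\geq1$.

1. For a finite subgroup $\Gamma\subset SL_2(K)$, the scheme $\operatorname{Hilb}^n(\mathbb A^2/\Gamma)$ is isomorphic to a moduli scheme $\mathcal M_\zeta(\alpha)$ of the framed McKay quiver, specified in §6.
2. If $S$ is a quasi-projective surface with at most ADE singularities, then $\operatorname{Hilb}^n(S)$ is reduced and normal, with canonical singularities.

**Corollary D.** Over $\mathbb C$, the following are reduced and normal:

- the moduli schemes of Gieseker semistable sheaves on a K3 or abelian surface, for every Mukai vector and every polarization;
- the Bridgeland moduli spaces of K3 surfaces and of cubic fourfolds considered in [AS], including those on totally semistable walls.

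Arbarello and Saccà [AS] proved normality of the latter spaces away from totally semistable walls.

Unlike [SY], we need characteristic zero. We do not claim that $Z_\lambda(\alpha)$ itself is reduced.

## 2. Invariants

In this section $\Delta$ is any finite quiver and $R$ is its representation space for a dimension vector $\alpha$. Fix a set $J$ of vertices and put $G_J=\prod_{j\in J}GL(V_j)$.

A *bridge* is a path of positive length whose ends lie outside $J$ and whose intermediate vertices lie in $J$. Let $P$ be the polynomial ring, graded by path length, on the following symbols:

- $t_\gamma$, for each closed path $\gamma$ of positive length inside $J$, taken up to rotation;
- $z_{\gamma,k,l}$, for each bridge $\gamma$ and each matrix position $(k,l)$ of $x_\gamma$.

Map $P$ to $K[R]^{G_J}$ by $t_\gamma\mapsto\operatorname{tr}x_\gamma$ and $z_{\gamma,k,l}\mapsto(x_\gamma)_{kl}$.

The following lemma is classical invariant theory. For (a) see [Lu, Theorem 1.3], and for (c) see [CY, §2].

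**Lemma 2.1.**

(a) The map $P\to K[R]^{G_J}$ is surjective.

(b) It is bijective in degrees at most $d$ if $\alpha_j\ge d$ for all $j\in J$.

(c) Let $Z\subset R$ be defined by finitely many equations $x_\rho=0$, each $\rho$ being a linear combination of closed paths at one vertex. The kernel of the surjection $K[R]^{G_J}\to K[Z]^{G_J}$ is generated by:

- the entries of $x_{\gamma\rho\gamma'}$, where $\gamma\rho\gamma'$ has both ends outside $J$;
- the traces $\operatorname{tr}x_{\gamma\rho}$, where $\rho$ and the closed path $\gamma$ are based at a vertex of $J$.

Here $\gamma$ and $\gamma'$ may be trivial paths.

*Proof.* The degree $d$ part of $K[R]$ is the space of $\mathfrak S_d$-coinvariants of $(R^*)^{\otimes d}$. This tensor power is a direct sum, over $d$-tuples of arrows, of tensor products having at most $d$ factors $V_j$ for each $j$.

By Schur–Weyl duality, its $G_J$-invariants are spanned by the following tensors: contract each factor $V_j$, $j\in J$, with a factor $V_j^*$, using all such factors, and choose a basis vector in each remaining factor. These tensors are linearly independent if all $\alpha_j\ge d$. The group $\mathfrak S_d$ permutes the contraction patterns, and its orbits correspond to the monomials of degree $d$ in $P$. This proves (a) and (b).

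For (c), the Reynolds operator shows that an invariant in the ideal of $Z$ has the form $\sum_\rho\operatorname{tr}(F_\rho(x)x_\rho)$, with each $F_\rho$ a $G_J$-equivariant matrix-valued polynomial. Adjoin a new loop $y_\rho$ at the vertex of each $\rho$. The function $\sum_\rho\operatorname{tr}(F_\rho(x)y_\rho)$ is invariant and linear in the new loops. By (a), it is a $K[R]^{G_J}$-linear combination of generators containing exactly one new loop. Now substitute $y_\rho=x_\rho$. ∎

## 3. Reflections

Fix a loop-free vertex $i$. Put
$$U=\bigoplus_{c\in\overline Q,\ h(c)=i}V_{t(c)},\qquad r=\dim V_i,\qquad m=\dim U .$$
Then $(\alpha,\epsilon_i)=2r-m$. Collect the arrows at $i$ into maps
$$a=(x_{c^*})_c:V_i\to U,\qquad b=(\operatorname{sgn}(c)x_c)_c:U\to V_i,$$
and put $X=ab\in\operatorname{End}U$. Let $x'\in R'$ denote the remaining arrows. Then
$$\mu_i=ba,\qquad \mu_j=\mu'_j(x')-\sum_{c:j\to i}X_{cc}\quad(j\ne i),\tag{3.1}$$
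where $X_{cc}$ is a diagonal block of $X$ and $\mu'_j$ depends only on $x'$.

### On the wall

Let
$$D=K[\operatorname{End}U]/(\text{entries of }X^2,\ \operatorname{tr}X).$$
The equations of square-zero matrices are a classical subject [St, We]. We need only the following fact, which we prove with the usual Lefschetz action of $\mathfrak{sl}_2$.

**Lemma 3.1.** If $2r>m$, every $r\times r$ minor of $X$ is zero in $D$.

*Proof.* Let $\Lambda$ be the exterior algebra on $\xi_1,\dots,\xi_m,\eta_1,\dots,\eta_m$. For a matrix $Y$, put $\Omega_Y=\sum Y_{kl}\xi_k\eta_l$. Let $L$ be multiplication by $\Omega_{\rm id}$, and let $L^-=\sum_k\partial_{\eta_k}\partial_{\xi_k}$.

The commutator $[L,L^-]$ acts on $\Lambda^d$ by $d-m$. So $L$ and $L^-$ define a finite-dimensional representation of $\mathfrak{sl}_2$, and its lowering operator $L^-$ is injective on $\Lambda^d$ for $d>m$. Hence $L^-$ is injective on $D\otimes_K\Lambda^{2r}$.

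The Leibniz rule gives
$$L^-(\Omega_X^r)=r\operatorname{tr}(X)\,\Omega_X^{r-1}-r(r-1)\,\Omega_{X^2}\,\Omega_X^{r-2}=0$$
in $D\otimes\Lambda$. Therefore $\Omega_X^r=0$. Its coefficients are the $r\times r$ minors of $X$ multiplied by $\pm r!$. ∎

**Proposition 3.2.** Suppose that $\lambda_i=0$, $\alpha\in\mathbb N^I$ and $r=\alpha_i\ge1$. Adding $S_i$ induces a surjection
$$K[Z_\lambda(\alpha)]^{GL_r}\longrightarrow K[Z_\lambda(\alpha-\epsilon_i)]^{GL_{r-1}},$$
equivariant for $\prod_{j\ne i}GL(V_j)$. It is an isomorphism if $(\alpha,\epsilon_i)>0$.

*Proof.* By the first and second fundamental theorems for $GL_r$, the ring of invariants of pairs $(a,b)$ is $K[\operatorname{End}U]$ modulo the minors of size $r+1$.

Apply Lemma 2.1(c) to the two-vertex quiver with arrows $a,b$ and the single relation $ba$. Imposing $ba=0$ adds the relations $X^k=0$ for $k\ge2$ and $\operatorname{tr}X^k=0$ for $k\ge1$. So the invariant ring of the scheme $\{ba=0\}$ is
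$$D_r=D/(\text{minors of size }r+1).$$

By (3.1), the other equations of $Z_\lambda(\alpha)$ are $GL_r$-invariant. As polynomials in $X$ and $x'$, they do not depend on $r$. Linear reductivity gives
$$K[Z_\lambda(\alpha)]^{GL_r}=(D_r\otimes K[R'])/(\text{entries of }\mu_j-\lambda_j:\ j\ne i).$$

Adding $S_i$ changes neither $X$ nor $x'$. The map in the statement is therefore induced by the surjection $D_r\to D_{r-1}$. If $2r>m$, then $D_r=D=D_{r-1}$ by Lemma 3.1. ∎

*Proof of Theorem A(1).* If $\alpha\notin\mathbb N^I$, both schemes are empty. Otherwise $(\alpha,\epsilon_i)>0$ forces $\alpha_i\geq1$.

The scheme $\mathcal M_\zeta(\alpha)$ is Proj of the ring of semi-invariants for the powers of a character determined by $\theta$. Since $\theta_i=0$, this character is trivial on $GL(V_i)$. So we may first take $GL(V_i)$-invariants and then take semi-invariants for the other factors. Proposition 3.2 now gives the result. ∎

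The surjectivity in Proposition 3.2 also gives the following, for any value of $(\alpha,\epsilon_i)$:
$$\text{if }\zeta_i=0,\text{ then }\mathcal M_\zeta(\alpha-\epsilon_i)\to\mathcal M_\zeta(\alpha)\text{ is a closed immersion.}\tag{3.2}$$

### Off the wall

The next lemma is known [CBH, Ma, SY, Zh]. We include a proof in the present generality.

**Lemma 3.3.** If $\zeta_i\ne0$, then $\mathcal M_\zeta(\alpha)\cong\mathcal M_{s_i\zeta}(s_i\alpha)$.

*Proof.* Interchanging the two sides if necessary, assume $\theta_i\ge0$.

In a $\theta$-semistable module, $b$ is surjective. If $\lambda_i\ne0$, this follows from $ba=\lambda_i$. If $\theta_i>0$, it follows by testing the submodule obtained by replacing $V_i$ with $\operatorname{im}b$. Similarly, in a semistable module for $s_i\zeta$, the corresponding map $a'$ is injective.

Given a module $M$ with $b$ surjective, define $M'$ by
$$V_i'=\ker b,\qquad a'=\text{inclusion},\qquad b'=X-\lambda_i,$$
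leaving the other data unchanged. Then $b'a'=-\lambda_i$ and $X'=X-\lambda_i$. By (3.1), $M'$ satisfies the relations for $s_i\lambda$, and it has dimension vector $s_i\alpha$.

Conversely, given $M'$ with $a'$ injective, take $V_i=\operatorname{coker}a'$, let $b$ be the projection, and let $a$ be induced by $X'+\lambda_i$. These constructions are mutually inverse, also for families of vector bundles over an arbitrary $K$-scheme.

It remains to compare semistability. Fix subspaces $N_j\subset V_j$ for $j\ne i$, and put $N_U=\bigoplus_c N_{t(c)}\subset U$. They extend to a submodule of $M$ exactly when they are preserved by $x'$ and $XN_U\subset N_U$. The condition for $M'$ is the same.

Among these extensions, $\theta$ is smallest for $N_i=bN_U$, and $s_i\theta$ is smallest for $N_i'=N_U\cap\ker b$. Since $\dim N_i+\dim N_i'=\dim N_U$, the two dimension vectors are related by $s_i$. So the two minima agree, and $M$ is semistable if and only if $M'$ is.

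The stacks of semistable modules are therefore isomorphic. Good quotients are categorical quotients, so the moduli schemes are isomorphic. ∎

*Proof of Theorem A(2).* Take a reduced expression $w=s_{i_\ell}\cdots s_{i_1}$. Put $w_k=s_{i_k}\cdots s_{i_1}$ and $\beta_k=w_{k-1}^{-1}\epsilon_{i_k}$. The $\beta_k$ are the positive real roots made negative by $w$. Moreover,
$$(w_{k-1}\zeta)_{i_k}=\zeta(\beta_k),\qquad (w_{k-1}\alpha,\epsilon_{i_k})=(\alpha,\beta_k).$$

If $\zeta(\beta_k)\ne0$, the $k$th reflection gives an isomorphism by Lemma 3.3. Otherwise it fixes the parameter. It then either fixes the dimension vector or interchanges two vectors $\alpha'$ and $\alpha'-\epsilon_{i_k}$ with $(\alpha',\epsilon_{i_k})=1$. In the latter case, apply Theorem A(1). ∎

## 4. Extended Dynkin quivers

In this section $Q$ is extended Dynkin, with extending vertex $0$ and minimal imaginary root $\delta$. Let $\Gamma\subset SL_2(K)$ be the corresponding group. We include the one-loop quiver, for which $\Gamma=1$. Put
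$$A=K[y_1,y_2]^\Gamma,\qquad J=I\setminus\{0\}.$$

Let $T=K\langle y_1,y_2\rangle\rtimes\Gamma$ and $\overline T=K[y_1,y_2]\rtimes\Gamma$. Choose one primitive idempotent $f_i$ in each matrix block of $K\Gamma$, with $f_0=|\Gamma|^{-1}\sum_g g$. The $i$th block has size $\delta_i$. Put $f=\sum_i f_i$.

By [CBH, §3], there is a graded isomorphism $K\overline Q\cong fTf$ that sends the vertex idempotent $e_i$ to $f_i$, and $\rho_i$ to $\kappa_if_i[y_1,y_2]$ for some $\kappa_i\in K^\times$. It gives $\Pi\cong f\overline Tf$ and $e_0\Pi e_0=Af_0$. We identify $e_0\Pi e_0$ with $A$.

Since $TfT=T$, Morita invariance of the quotient by commutators gives
$$fTf\cap[T,T]=[fTf,fTf],\tag{4.1}$$
and likewise for $\overline T$.

**Lemma 4.1.**

(a) There is a graded linear map $\tau:\Pi\to A$ that vanishes on $[\Pi,\Pi]$ and is the identity on $A$. For $s\in\Pi$ homogeneous of positive degree, $s-\tau(s)\in[\Pi,\Pi]$.

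(b) For every $q\in A$ homogeneous of degree $d$, there are elements $q_i\in e_iK\overline Qe_i$ of degree $d$ such that $q_0$ lifts $q$ and $\sum_iq_i\rho_i\in[K\overline Q,K\overline Q]$.

*Proof.* (a) Define $\tau$ on $\overline T$ by
$$\tau\Big(\sum_g s_g\,g\Big)=\sum_{h\in\Gamma}h(s_1).$$
It vanishes on commutators, because for polynomials $s,s'$ the polynomials $s\,g(s')$ and $s'g^{-1}(s)$ have the same sum of $\Gamma$-translates. Also $\tau(qf_0)=q$ for $q\in A$.

For a linear form $\ell$ and a polynomial $s'$, we have $[\ell,s'g]=(\ell-g(\ell))s'g$. If $g\ne1$, then $1-g$ is invertible on linear forms, since $g$ has finite order and determinant one. So every positive-degree polynomial multiple of $g\neq1$ is a sum of commutators. For $s\in\overline T$ of positive degree, it follows that
$$s\equiv s_1\equiv|\Gamma|^{-1}\tau(s)\equiv\tau(s)f_0\pmod{[\overline T,\overline T]}.$$
Restrict to $f\overline Tf$ and use (4.1).

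(b) Let $\tilde q\in K\langle y_1,y_2\rangle^\Gamma$ be the symmetrization of $q$. It is a linear combination of powers $\ell^d$ of nonzero linear forms. Choose $\ell'$ with $[\ell,\ell']=[y_1,y_2]$. Then $\ell^d[y_1,y_2]=[\ell,\ell^d\ell']$, so $z=\tilde q\,[y_1,y_2]$ lies in $[T,T]$.

The element $z$ commutes with $K\Gamma$. Writing $1\in K\Gamma$ as a sum of diagonal matrix units gives $z\equiv\sum_i\delta_if_iz$ modulo $[T,T]$. By (4.1), the elements $q_i=\kappa_0\kappa_i^{-1}\delta_if_i\tilde q$ have the required properties. ∎

Let $Y(\alpha)$ be the scheme of triples $(x,v,u)\in R(\alpha)\times V_0\times V_0^*$ satisfying
$$\mu_0(x)+vu=0,\qquad\mu_j(x)=0\quad(j\in J).$$
The next lemma is a scheme-theoretic form of a familiar property of the ADHM equations; compare [GG].

**Lemma 4.2.** For every path $\gamma$ from $0$ to $0$ in $\overline Q$, including the trivial path, $ux_\gamma v=0$ in $K[Y(\alpha)]$.

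*Proof.* Put $\varphi(\gamma)=ux_\gamma v$ and use induction on the length $d$. In degree $d$ we have $\varphi(\gamma\rho_j\gamma')=0$ for $j\in J$. By induction,
$$\varphi(\gamma\rho_0\gamma')=-\varphi(\gamma)\varphi(\gamma')=0 .$$
So in degree $d$ the map $\varphi$ factors through $A$. It is therefore enough to evaluate it on the lifts $q_0$ of Lemma 4.1(b). For these,
$$\varphi(q_0)=\operatorname{tr}(x_{q_0}vu)=-\sum_i\operatorname{tr}x_{q_i\rho_i}=0.\qquad∎$$

Let $\operatorname{Rep}_nA$ be the scheme of unital algebra homomorphisms $A\to M_n$. Write $O$ for its coordinate ring and $\pi:A\to M_n(O)$ for the universal representation. The ring $O$ is graded and is generated by the entries of the matrices $\pi(q)$.

For a $\Pi$-module, $V_0$ is a module over $e_0\Pi e_0=A$. This gives the map in the next proposition. Its surjectivity is essentially in [CY]; the new point is injectivity. The idea of enlarging the dimension vector away from $0$ appears in [CGGS, BG].

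**Proposition 4.3.** The natural map $O\to K[Z(n\delta)]^{G_J}$ is an isomorphism. Thus
$$Z(n\delta)/\!/G_J\cong\operatorname{Rep}_nA$$
as $GL_n$-schemes.

*Proof.* For $\alpha$ with $\alpha_0=n$, put $B_\alpha=K[Z(\alpha)]^{G_J}$, and let $r_\alpha:O\to B_\alpha$ be the natural graded homomorphism. These homomorphisms are compatible with adding the modules $S_j$, $j\in J$.

*Step 1: enlarging the dimension vector.* Let $\alpha=n\delta+\beta$ with $0\ne\beta\in\mathbb N^J$. The form is positive definite on $\mathbb Z^J$, and $\delta$ is in its radical on $\mathbb Z^I$. Hence $(\alpha,\beta)=(\beta,\beta)>0$, and some $j$ with $\beta_j>0$ satisfies $(\alpha,\epsilon_j)>0$.

Proposition 3.2 gives $B_\alpha\cong B_{\alpha-\epsilon_j}$. Repeating this, we obtain a graded isomorphism $B_\alpha\cong B_{n\delta}$ that identifies $r_\alpha$ with $r_{n\delta}$.

*Step 2: surjectivity.* Entries of bridges lie in the image of $r_\alpha$. For a closed path $\gamma$ of positive length, Lemma 4.1(a) gives
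$$\operatorname{tr}x_\gamma=r_\alpha\big(\operatorname{tr}\pi(\tau(\gamma))\big).$$
So $r_\alpha$ is surjective by Lemma 2.1(a).

*Step 3: injectivity.* Fix $d$. By Step 1 we may assume $\alpha_j\ge d$ for all $j\in J$. Define a graded homomorphism $\Phi:P\to O$ by
$$\Phi(z_{\gamma,k,l})=\pi(\gamma)_{kl},\qquad \Phi(t_\gamma)=\operatorname{tr}\pi(\tau(\gamma)).$$
By Lemma 2.1(b), we may identify $P$ with $K[R(\alpha)]^{G_J}$ in degrees at most $d$. In these degrees the following identities hold.

- For every path $\gamma$ from $0$ to $0$, we have $\Phi((x_\gamma)_{kl})=\pi(\gamma)_{kl}$. Indeed, $\gamma$ is a product of bridges.
- For every closed path $\gamma$ of positive length, we have $\Phi(\operatorname{tr}x_\gamma)=\operatorname{tr}\pi(\tau(\gamma))$. If $\gamma$ avoids $0$, this is the definition. Otherwise, rotate $\gamma$ to start at $0$, which changes neither side, and use the first identity.

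The right-hand sides depend only on classes in $\Pi$. So $\Phi$ annihilates all the generators in Lemma 2.1(c) of degree at most $d$. These generators are homogeneous, so $\Phi$ descends to $(B_\alpha)_{\le d}$. It respects products of total degree at most $d$.

By the first identity, $\Phi r_\alpha$ fixes the generators of $O$ of degree at most $d$. Hence it is the identity on $O_{\le d}$. Since $d$ was arbitrary, $r_{n\delta}$ is injective. ∎

We recover the following known result [CY, §3]. The argument is Deligne's norm construction; see also [Va].

**Corollary 4.4.** $N(n\delta)\cong\operatorname{Sym}^n(\mathbb A^2/\Gamma)$. In particular, it is reduced of dimension $2n$.

*Proof.* By Proposition 4.3, $K[N(n\delta)]=O^{GL_n}$. The polynomial map $q\mapsto\det\pi(q)$ is multiplicative and homogeneous of degree $n$. It therefore defines an algebra homomorphism
$$(A^{\otimes n})^{\mathfrak S_n}\to O^{GL_n},\qquad q^{\otimes n}\mapsto\det\pi(q).$$
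The coefficient of $t$ in $(1+tq)^{\otimes n}$ maps to $\operatorname{tr}\pi(q)$. These traces generate $O^{GL_n}$, so the homomorphism is surjective. Restriction to diagonal representations gives a left inverse. ∎

## 5. Reducedness

### The parameter zero

We use the following result of Crawley-Boevey, in the case $\lambda=0$.

**Theorem 5.1** ([CB1, Theorems 1.2, 1.3 and 8.1]). Suppose that $Q$ is connected, and that $\alpha_i>0$ and $(\alpha,\epsilon_i)\le0$ for all $i$. Then at least one of the following holds.

- **(0)** There is a simple $\Pi$-module of dimension vector $\alpha$. In this case $Z(\alpha)$ is reduced and $\dim N(\alpha)=2p(\alpha)$.
- **(I)** $Q$ is extended Dynkin and $\alpha=n\delta$.
- **(II)** $I=I'\sqcup I''$, exactly one arrow of $Q$ joins the two parts, and $\alpha$ equals $1$ at both its ends.
- **(III)** $I=I'\sqcup I''$, exactly one arrow of $Q$ joins the two parts, and $\alpha$ equals $1$ at its end in $I'$. The quiver on $I''$ is extended Dynkin, the other end of the arrow is an extending vertex, and $\alpha|_{I''}=n\delta$.

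The induction below follows the one used for varieties in [CB2]. Sections 3 and 4 allow each step to be carried out for schemes.

**Proposition 5.2.** For every quiver and every nonzero $\alpha\in\mathbb N^I$, the scheme $N(\alpha)$ is reduced and $\dim N(\alpha)\ge2p(\alpha)$.

*Proof.* Use induction on $\sum_i\alpha_i$, and replace $Q$ by the support of $\alpha$. If $\alpha=\epsilon_i$, then $N(\alpha)$ is an affine space of dimension $2p(\alpha)$. Assume from now on that $\sum_i\alpha_i\geq2$.

If $Q$ is disconnected, split it into two parts. Then $N(\alpha)=N(\alpha')\times N(\alpha'')$ and $p(\alpha)=p(\alpha')+p(\alpha'')-1$. Induction applies, because a product of reduced $K$-schemes is reduced.

If $(\alpha,\epsilon_i)>0$ for some $i$, then $i$ is loop-free. Theorem A(1) gives $N(\alpha)\cong N(\alpha-\epsilon_i)$. Moreover,
$$p(\alpha-\epsilon_i)=p(\alpha)+(\alpha,\epsilon_i)-1\ge p(\alpha),$$
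so induction applies again.

Otherwise Theorem 5.1 applies. Case (0) is immediate. Case (I) is Corollary 4.4, since $p(n\delta)=1$.

In cases (II) and (III), write $\alpha=\alpha'+\alpha''$ according to the partition. Let $v$ be the matrix of the arrow of $\overline Q$ from $I'$ to $I''$, and let $u$ be that of the opposite arrow. We claim that
$$ux_\gamma v=0\quad\text{in }K[Z(\alpha)]\tag{5.1}$$
for every closed path $\gamma$ inside $I''$ based at the head of $v$.

In case (II), summing the traces of the relations over $I''$ gives $uv=0$. This proves (5.1), because $u$, $v$ and $x_\gamma$ are scalars. In case (III), the relations at $I''$ are those of $Y(n\delta)$, up to the sign of $u$. So (5.1) follows from Lemma 4.2.

The closed subscheme $u=v=0$ of $Z(\alpha)$ is $Z(\alpha')\times Z(\alpha'')$. By linear reductivity and Lemma 2.1(a), the kernel of the surjection
$$K[N(\alpha)]\to K[N(\alpha')\times N(\alpha'')]$$
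is generated by traces of closed paths involving $u$ or $v$. After rotation, the matrix of such a path has a factor $ux_\gamma v$. Its trace vanishes by (5.1). Hence $N(\alpha)\cong N(\alpha')\times N(\alpha'')$, which is reduced by induction.

Finally, $p(\alpha)=p(\alpha')+p(\alpha'')$ in case (II). In case (III), $p(\alpha)=p(\alpha')+n$ and $\dim N(\alpha'')=2n$. The dimension bound follows in both cases. ∎

### Arbitrary parameters

The following local description is due to Crawley-Boevey [CB3] and Bellamy–Schedler [BS]; see also [Zh, §2]. We give the proof because we need it for schemes.

**Proposition 5.3.** Let $\alpha\ne0$. The completed local ring of $\mathcal M_\zeta(\alpha)$ at any closed point is isomorphic to the completed local ring at the origin of $N_{Q'}(k)$, for some quiver $Q'$ and some $k\neq0$ with $p_{Q'}(k)=p(\alpha)$.

*Proof.* We use Luna's fundamental lemma [Luna] in the following form. Let $X_1\to X_2$ be an equivariant map of smooth affine varieties with an action of a reductive group. Suppose that it is étale at a point with closed orbit, and maps this orbit injectively onto a closed orbit. After shrinking $X_1$ to a saturated neighbourhood of the point, the map of quotients is étale, and $X_1\to X_2$ is its base change. By linear reductivity, this conclusion persists for any invariant closed subscheme of $X_2$ and its scheme-theoretic preimage.

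Represent the given point by $x=\bigoplus_tx_t^{\oplus k_t}$, where the $x_t$ are pairwise nonisomorphic $\theta$-stable modules of dimension vectors $\beta_t$. The stabilizer of $x$ is $H=\prod_tGL_{k_t}$. The trace form gives an orthogonal decomposition $\mathfrak g=\mathfrak h\oplus\mathfrak m$.

The space $R=R(\alpha)$ has a symplectic form $\omega$ with $\operatorname{tr}(\xi\mu(y))=\frac12\omega(\xi y,y)$ for $\xi\in\mathfrak g$. So $d\mu_x$ has kernel $(\mathfrak gx)^\perp$ and image $\mathfrak m$. Since $\mu(x)=\lambda$ is $G$-invariant, $\mathfrak gx$ is isotropic.

Choose an $H$-stable complement $F$ to $\mathfrak gx$ in $(\mathfrak gx)^\perp$. It is symplectic. Then choose an $H$-stable Lagrangian complement $E$ to $\mathfrak gx$ in $F^\perp$. We obtain
$$R=\mathfrak gx\oplus E\oplus F,\qquad d\mu_x:E\xrightarrow{\sim}\mathfrak m .$$

For $y\in E$ and $z\in F$,
$$\mu(x+y+z)-\lambda=d\mu_x(y)+\mu(y+z).$$
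Since $E$ is $H$-stable, isotropic and orthogonal to $F$, the $\mathfrak h$-component of this expression is $\mu_F(z)$, where $\mu_F$ is the moment map of $H$ on $F$. Call the $\mathfrak m$-component $\psi_1(y,z)$. The map
$$\psi:E\oplus F\to\mathfrak m\oplus F,\qquad(y,z)\mapsto(\psi_1(y,z),z)$$
is $H$-equivariant, fixes $0$, and is étale at $0$. As schemes,
$$Z_\lambda(\alpha)\cap(x+E+F)\cong\psi^{-1}\big(\{0\}\times\mu_F^{-1}(0)\big).$$

Choose a semi-invariant $\sigma$ for a positive multiple of $\theta$ with $\sigma(x)\ne0$. The orbit of $x$ is closed in the affine open set $\{\sigma\neq0\}$ [Ki]. Apply Luna's lemma to $G\times^H(x+E+F)\to R$ over this open set, and then to $\psi$. This identifies the required completed local ring with that of $\mu_F^{-1}(0)/\!/H$ at $0$.

It remains to identify $F$. As $H$-modules, $F\oplus\mathfrak g^{\oplus2}\cong R\oplus\mathfrak h^{\oplus2}$. Hence
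$$F\cong\bigoplus_{s,t}\operatorname{Hom}(K^{k_s},K^{k_t})^{\oplus n_{st}},$$
where $n_{tt}=2p(\beta_t)$ and $n_{st}=-(\beta_s,\beta_t)$ for $s\ne t$. These integers are nonnegative: $n_{tt}$ is the dimension of the space $F$ constructed for $x_t$, and for $s\ne t$ the number $n_{st}$ is the multiplicity of an irreducible $H$-module in $F$.

So $F\cong R_{Q'}(k)$ for a quiver $Q'$ with $(\epsilon_s,\epsilon_t)_{Q'}=(\beta_s,\beta_t)$. In particular, $p_{Q'}(k)=p(\alpha)$.

This isomorphism can be chosen to be symplectic. Indeed, two invariant symplectic forms differ by an invertible self-adjoint $H$-endomorphism, and a square root that is a polynomial in this endomorphism carries one form to the other. Thus $\mu_F^{-1}(0)/\!/H\cong N_{Q'}(k)$. ∎

*Proof of Theorem B.* The case $\alpha=0$ is trivial. Each $N_{Q'}(k)$ is reduced by Proposition 5.2. Its underlying variety is normal by [CB3, Theorem 1.1]. A local ring of a finite type $K$-scheme is reduced, or normal, if and only if its completion is. The theorem follows from Proposition 5.3. ∎

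The scheme $N_{Q'}(k)$ is a cone, so its dimension equals its dimension at the origin. Propositions 5.2 and 5.3 therefore also give
$$\dim\mathcal M_\zeta(\alpha)\ge2p(\alpha)\quad\text{whenever }\alpha\ne0\text{ and }\mathcal M_\zeta(\alpha)\neq\emptyset.\tag{5.2}$$

*Proof of Theorem A(3).* Sufficiency follows from (2). For necessity, suppose that all the schemes $\mathcal M_{w\zeta}(w\alpha)$ are isomorphic, and that a real root $\beta$ satisfies $\zeta(\beta)=0$ and $m=|(\alpha,\beta)|\ge2$.

Translating $(\zeta,\alpha)$ by an element of $W$, we may assume that $\zeta_i=0$ and $(\alpha,\epsilon_i)=-m$ for a loop-free vertex $i$. By (3.2), there are closed immersions
$$\mathcal M_\zeta(\alpha)\hookrightarrow\mathcal M_\zeta(\alpha+\epsilon_i)\hookrightarrow\mathcal M_\zeta(\alpha+m\epsilon_i)=\mathcal M_{s_i\zeta}(s_i\alpha).$$
The outer terms are nonempty of dimension $2p(\alpha)$. By (5.2), the middle term has dimension at least
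$$2p(\alpha+\epsilon_i)=2p(\alpha)+2(m-1)>2p(\alpha).$$
This is a contradiction. ∎

*Proof of Corollary D.* These spaces are good moduli spaces of semistable objects in 2-Calabi–Yau categories. By Davison's local structure theorem [Da, §5], each is étale locally isomorphic to a scheme $N(\alpha)$ for a suitable quiver; see also [AS] for the Bridgeland case. Apply Theorem B. ∎

## 6. Hilbert schemes

Keep the notation of §4. Add a vertex $\infty$ and an arrow $\infty\to0$ to $Q$. For this framed quiver, take
$$\alpha=\epsilon_\infty+n\delta,\qquad\lambda=0,\qquad\theta_\infty=-n,\quad\theta_0=1,\quad\theta_j=0\ \ (j\in J).$$

*Proof of Theorem C(1).* The relation at $\infty$ is $uv=0$, which holds on $Y(n\delta)$ by Lemma 4.2. Hence $Z(\alpha)=Y(n\delta)$.

A submodule not containing $V_\infty$ has nonnegative $\theta$-value. A submodule containing $V_\infty$ has nonnegative $\theta$-value exactly when it contains $V_0$. So a module is semistable exactly when the vectors $x_\gamma v$ span $V_0$, where $\gamma$ runs over paths from $0$ to $0$ in $\overline Q$.

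The semistable locus is therefore covered by the open subschemes on which some
$$\det(x_{\gamma_1}v,\dots,x_{\gamma_n}v)$$
is invertible. On each of these, Lemma 4.2 implies that $u=0$ in the coordinate ring. Consequently, as schemes,
$$Y(n\delta)^{\theta\text{-ss}}=(Z(n\delta)\times K^n)^{\rm cyc},$$
where "cyc" denotes the open condition that $v$ generates the $A$-module $V_0$.

These determinants are $G_J$-invariant. Proposition 4.3 therefore gives
$$Y(n\delta)^{\theta\text{-ss}}/\!/G_J\cong(\operatorname{Rep}_nA\times K^n)^{\rm cyc}.$$

For a commutative $K$-algebra $C$, a $C$-point of the right-hand side is a quotient of $A\otimes C$ by an ideal, together with a $C$-basis of $n$ elements. So this scheme is the frame bundle of the universal rank $n$ bundle on $\operatorname{Hilb}^n(\operatorname{Spec}A)$. The group $GL(V_\infty)$ acts on it through the centre of $GL_n$. Taking the remaining quotient gives
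$$\mathcal M_{(0,\theta)}(\epsilon_\infty+n\delta)\cong\operatorname{Hilb}^n(\mathbb A^2/\Gamma).\qquad∎$$

*Proof of Theorem C(2).* The reduction to the local case is as in [CY]. Take a subscheme of $S$ of length $n$, with connected components of lengths $n_k$ supported at points $s_k$. Its infinitesimal deformation functor is the product of those of its components.

The $k$th factor depends only on the ideal of that component in $\widehat{\mathcal O}_{S,s_k}$. This ring is isomorphic to $K[[y_1,y_2]]^{\Gamma_k}$ for a finite, possibly trivial, subgroup $\Gamma_k\subset SL_2(K)$.

Hence the completed local ring of $\operatorname{Hilb}^n(S)$ at this point is a completed local ring of
$$\prod_k\operatorname{Hilb}^{n_k}(\mathbb A^2/\Gamma_k).$$
This product is reduced and normal by Theorems C(1) and B. So $\operatorname{Hilb}^n(S)$ is reduced and normal. It therefore equals $\operatorname{Hilb}^n(S)_{\rm red}$, which has canonical singularities by [CY, Theorem 1.1]. ∎
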